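# The Eyring–Kramers law at all frictions: Kramers' turnover, with and without symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponentially small eigenvalues of Langevin dynamics in a Morse potential, when the temperature $\varepsilon$ tends to zero and the friction $\gamma$ depends on it. They are asymptotic to the eigenvalues of an explicit Markovian jump process. In dimension one this holds uniformly in $\gamma\in(0,\infty)$, which proves the turnover formulas predicted by Mel'nikov and Meshkov. In any dimension the Kramers–Langer rates are valid whenever $\gamma\gg\varepsilon$, and this range is optimal. Minima and saddles may have equal heights. At weak friction, symmetries produce jumps between non-neighbouring wells, and a correction to the Eyring–Kramers law that depends on the irreducible representation.

*2020 Mathematics Subject Classification.* 60J60, 82C31 (primary), 35P15, 60J27 (secondary).

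## 1 Introduction

The Eyring–Kramers law gives the rate at which thermal noise drives a particle out of a potential well. Kramers [Kr] derived it for the Langevin equation

$$dq_t=p_t\,dt,\qquad dp_t=-\nabla V(q_t)\,dt-\gamma p_t\,dt+\sqrt{2\gamma\varepsilon}\,dB_t .\tag{1.1}$$

Consider a one-dimensional well with minimum $x$ and barrier top $z$, and write $\omega=\sqrt{|V''|}$. He predicted the rate $\frac{\omega_x}{2\pi}e^{-[V(z)-V(x)]/\varepsilon}$, multiplied by

$$\kappa_z(\gamma)=\sqrt{1+\frac{\gamma^2}{4\omega_z^2}}-\frac{\gamma}{2\omega_z}\tag{1.2}$$

at moderate or strong friction, and by $\gamma I/\varepsilon$ at very weak friction. Here $I$ is the phase-space area enclosed by the orbit at the barrier energy. The first factor decreases with $\gamma$ and the second increases. Kramers left open how one passes into the other, and this *turnover problem* became a central question of reaction-rate theory [HTB].

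Mel'nikov and Meshkov [MM] proposed the interpolating factor $\kappa_z(\gamma)\Upsilon(\gamma I/\varepsilon)$, where

$$\Upsilon(\Delta)=\exp\Big\{\frac1{2\pi}\int_{\mathbb R}\log\big(1-e^{-\Delta(x^2+1/4)}\big)\frac{dx}{x^2+1/4}\Big\}.\tag{1.3}$$

One has $\Upsilon(\Delta)\sim\Delta$ as $\Delta\to0$, and $\Upsilon(\Delta)\to1$ as $\Delta\to\infty$. Their argument is formal, as are its extensions [PGH, Me, GP] and Langer's version of (1.2) in higher dimension [La].

The rigorous theory treats the two parameters separately. The overdamped law was proved in [BEGK, BGK]. For (1.1) at fixed friction, sharp asymptotics are due to Hérau, Hitrik and Sjöstrand [HHS]; see also [BLM, LRS, De]. The limits $\gamma\to0$ and $\gamma\to\infty$ at fixed temperature are studied in [FW, HP] and [Wa], respectively. Bounds involving both parameters, without sharp prefactors, are given in [HeN]. We know of no proof of (1.3), nor of the range of frictions in which (1.2) is valid.

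Symmetries add a further question. Berglund and Dutercq [BD] took as given a jump process with Eyring–Kramers rates between neighbouring minima, and computed the effect of a symmetry group on its eigenvalues. For overdamped diffusions, potentials with equal critical heights were then treated by Michel [Mi]. With inertia, it is no longer clear what the jump process should be. A symmetric potential has several barriers of the same height, and a weakly damped particle that clears one of them may clear the next.

We answer both questions. Theorem 3.1 identifies the jump process and shows that it gives all the small eigenvalues of (1.1), and the dynamics on all time scales. It covers every friction in dimension one, and all $\gamma\gg\varepsilon$ in any dimension. It also shows that in dimension $d\ge2$ there is no turnover at $\gamma\asymp\varepsilon$ unless the Hamiltonian flow has a saddle connection.

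The proof studies the resolvent at a rate between the transition rates and the relaxation rate inside the wells. This idea is related to the reactive-flux method [Ch], to soft measures [BG] and to the resolvent approach of [LMS]. Lemma 5.1 adapts the $L^2$ method of hypocoercivity [DMS]. Section 6.2 uses the description of the exit from an unstable equilibrium found in [Ki, Ba]. The limiting problem of Section 7 and its solution by the Wiener–Hopf method come from [MM, Me]. Similar boundary layers occur in cellular flows [NPR].

Section 2 defines the jump process, Section 3 states the main result, and Section 4 gives explicit examples. Section 5 reduces the result to an estimate of fluxes. That estimate is proved in Section 6 above the turnover, and in Section 7 at and below it. Appendix A contains the Wiener–Hopf computations.

*Notations:* We put

$$\Gamma=\gamma/\varepsilon,\qquad\gamma_*=\min(\gamma,1/\gamma),\qquad w=\min(\Gamma,1,1/\gamma),$$

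so that $\gamma_*\le w\le\gamma_*/\varepsilon$ for $\varepsilon\le1$. Constants do not depend on $\varepsilon$ or $\gamma$, and $o(\cdot)$ refers to $\varepsilon\to0$.

## 2 Setting

### 2.1 Langevin dynamics

Let $V$ be a smooth Morse function on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with local minima $x_1,\dots,x_n$, $n\ge2$. Put $H=\frac12|p|^2+V(q)$. The process $X_t=(q_t,p_t)$ has the invariant probability measure

$$\mu=Z^{-1}e^{-H/\varepsilon}dq\,dp=m(dq)\,\mathcal M(dp),$$

where $\mathcal M$ is the centred Gaussian of covariance $\varepsilon\,\mathrm{Id}$. Its generator is

$$L=\mathcal A+\gamma(\varepsilon\Delta_p-p\cdot\nabla_p),\qquad\mathcal A=p\cdot\nabla_q-\nabla V\cdot\nabla_p .$$

Norms and scalar products are those of $L^2(\mu)$.

We use the following standard facts [HN, BL]. The space $C_c^\infty$ is a core for $L$, the resolvent is compact, and $L^*=RLR$, where $R$ reverses $p$. For $u$ in the domain of $L$,

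$$D(u):=\gamma\varepsilon\|\nabla_pu\|^2=-\operatorname{Re}\langle u,Lu\rangle .$$

If moreover $f,\mathcal Af,\nabla_pf\in L^2(\mu)$, then

$$\langle f,Lu\rangle=-\langle\mathcal Af,u\rangle-\gamma\varepsilon\langle\nabla_pf,\nabla_pu\rangle .\tag{2.1}$$

Let $\Omega_i$ be the basin of attraction of $x_i$ for $\dot q=-\nabla V$, and let $\mu_i=m(\Omega_i)$. We identify $a\in\mathbb C^n$ with the function equal to $a_i$ on $\Omega_i\times\mathbb R^d$. The orthogonal projection onto these functions is denoted $\Pi$, and $\Pi^\perp=1-\Pi$.

### 2.2 Levels and wells

A *saddle* is a critical point of index 1, and a *level* is the value of $V$ at a saddle. The *wells* of level $h$ are the connected components of $\{V<h\}$.

Near a saddle $z$ of height $h$, the set $\{V<h\}$ has two components. They lie in wells $z^-$ and $z^+$, which may coincide. When $d=1$, $z^+$ is on the right. Near any other point of height $h$, the set $\{V<h\}$ is connected or empty.

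A *cluster* is the family of wells contained in one component of $\{V\le h\}$. Any two wells of a cluster are joined by a chain of saddles. For a function $a$ on the wells of level $h$, we write $[a]_z=a(z^+)-a(z^-)$.

Let $-\omega_z^2$ be the negative eigenvalue of $\nabla^2V(z)$, and define $\kappa_z$ by (1.2). The *Kramers form* of level $h$ is

$$\mathcal E^K_h(a,b)=\sum_{z:\,V(z)=h}A_z\kappa_z(\gamma)[a]_z[b]_z,\qquad A_z=\frac{(2\pi)^{d-1}\omega_z}{\sqrt{|\det\nabla^2V(z)|}} .$$

### 2.3 The energy walk in dimension one

Let $d=1$, and fix a level $h$ and a number $c>0$. Each end of a well $W$ is a saddle or a turning point ($V'\ne0$). The action of $W$ is

$$I_W=2\int_W\sqrt{2(h-V)}\,dq .$$

An *arc* is a pair $\alpha=(W,\sigma)$ with $\sigma=\pm$. It stands for a crossing of $W$ in direction $\sigma$. For $E\in\mathbb R$, its *successor* $\alpha'(E)$ is $(z^\sigma,\sigma)$ if the far end of $W$ is a saddle $z$ and $E>0$. Otherwise it is $(W,-\sigma)$.

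The *energy walk* is the following Markov chain. From $(\alpha,E)$, draw a Gaussian variable $E'$ with mean $E-\delta$ and variance $2\delta$, where $\delta=cI_W/2$, and go to $(\alpha'(E'),E')$. The variable $E$ represents $(H-h)/\varepsilon$.

Almost surely $E_k\to-\infty$, so the walk ends up in a well $W_\infty$. Put $U_b(\alpha,E)=\mathbb E^{(\alpha,E)}\,b(W_\infty)$. Since $e^{E_k}$ is a martingale,

$$U_b((W,\sigma),E)=b(W)+O(e^E)\qquad(E\to-\infty).\tag{2.2}$$

We define

$$\mathcal E_h^c(a,b)=\sum_{z:\,V(z)=h}[a]_z\int_0^\infty\big[U_b((z^+,+),E)-U_b((z^-,-),E)\big]e^{-E}dE,$$

$$\mathcal E_h^0(a,b)=\sum_WI_W\,\big(a(W)-\bar a\big)\big(b(W)-\bar b\big),$$

where the bar denotes the average over the cluster of $W$, weighted by the actions.

**Proposition 2.1.** *The form $\mathcal E^c_h$ is symmetric and nonnegative. Its kernel consists of the functions that are constant on clusters, and $\mathcal E_h^c(1_W,1_{W'})\le0$ for $W\ne W'$. It depends continuously on $c$. Moreover $\mathcal E^c_h/c\to\mathcal E^0_h$ as $c\to0$, and $\mathcal E^c_h(a,b)\to\sum_z[a]_z[b]_z$ as $c\to\infty$.*

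### 2.4 The jump process

Put $\mathcal E_h=\mathcal E_h^{\Gamma}$ if $d=1$ and $\gamma\le\sqrt\varepsilon$, and $\mathcal E_h=\mathcal E_h^K$ otherwise. By Proposition 2.1, the two definitions agree asymptotically when $\varepsilon\ll\gamma\ll1$.

For $i\ne j$, let $h$ be the least number such that $x_i$ and $x_j$ belong to the same component of $\{V\le h\}$. Then $x_i$ and $x_j$ lie in distinct wells $W,W'$ of level $h$. Let these wells contain $n_W$ and $n_{W'}$ minima, and set

$$Q_{ij}=-\frac{J_h}{\mu_i}\,\frac{\mathcal E_h(1_W,1_{W'})}{n_Wn_{W'}},\qquad J_h=Z^{-1}\varepsilon^de^{-h/\varepsilon}.\tag{2.3}$$

With zero row sums, $Q$ generates a jump process that is reversible for $(\mu_i)$. By Laplace's method,

$$\frac{J_h}{\mu_i}=\frac{\sqrt{\det\nabla^2V(x_i)}}{(2\pi)^d}\,e^{-[h-V(x_i)]/\varepsilon}\,[1+o(1)].$$

We denote the eigenvalues of $-Q$ by $0=\nu_1<\nu_2\le\dots\le\nu_n$.

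## 3 Results

Two orbits of the Hamiltonian flow $\dot q=p$, $\dot p=-\nabla V$ leave each saddle along its unstable direction. We say that $V$ has *no saddle connection* if none of these orbits converges to an equilibrium in forward time.

**Theorem 3.1 (Eyring–Kramers law with varying friction).** *Let $\gamma=\gamma(\varepsilon)>0$, and assume one of the following:*

- *(i) $d=1$;*
- *(ii) $\gamma/\varepsilon\to\infty$;*
- *(iii) $d\ge2$, $\liminf\gamma/\varepsilon>0$, and $V$ has no saddle connection.*

*Then, as $\varepsilon\to0$:*

1. *The operator $-L$ has $n$ eigenvalues, counted with algebraic multiplicity, which satisfy*
$$\lambda_1=0,\qquad\lambda_k=\nu_k\,[1+o(1)],\quad k=2,\dots,n .$$
2. *For every $\delta>0$ and small enough $\varepsilon$, all its other eigenvalues satisfy $\operatorname{Re}\lambda\ge\gamma_*e^{-\delta/\varepsilon}$.*
3. *$\sup_{t\ge0}\|(e^{tL}-e^{tQ})\Pi\|\to0$.*

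*If a finite group of isometries of $\mathbb T^d$ preserves $V$, the eigenvalues in 1 can be paired within each isotypic component.*

In case (i) the function $\gamma(\varepsilon)$ is arbitrary, so the errors are uniform in $\gamma\in(0,\infty)$. The friction may, for instance, be much smaller than the Arrhenius factor.

Part 3 has a direct probabilistic meaning. Start (1.1) from $\mu$ conditioned on $q\in\Omega_i$, and suppose $V(x_j)\ge V(x_i)$. Then

$$\mathbb P(q_t\in\Omega_j)=(e^{tQ})_{ij}+o(1)$$

uniformly in $t$.

The theorem gives no rate of convergence. For $d\ge2$, it does not cover $\gamma\ll\varepsilon$, nor $\gamma\asymp\varepsilon$ in the presence of saddle connections.

## 4 Examples

### 4.1 The double well

Let $d=1$, and let $V$ have two minima and two maxima of different heights. Let $z$ be the lower maximum, and let $I_1,I_2$ be the actions of the two wells of level $V(z)$. The higher maximum only acts as a confining wall.

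**Corollary 4.1 (Mel'nikov–Meshkov formula).** *Put $\Delta_i=\gamma I_i/\varepsilon$. Uniformly in $\gamma>0$,*

$$\lambda_2=\kappa_z(\gamma)\,\frac{\Upsilon(\Delta_1)\Upsilon(\Delta_2)}{\Upsilon(\Delta_1+\Delta_2)}\sum_{i=1,2}\frac{\omega_{x_i}}{2\pi}e^{-[V(z)-V(x_i)]/\varepsilon}\,[1+o(1)].$$

### 4.2 Cyclic symmetry

Let $d=1$, and let $V$ have period $1/n$, with one minimum $x$ and one maximum $z$ per period. All wells have the same action $I$. The irreducible representations of $\mathbb Z/n\mathbb Z$ are indexed by $\theta=2\pi k/n$. Put $P(y)=\exp\{-\frac{\gamma I}{2\varepsilon}(y^2+\frac14)\}$.

**Corollary 4.2.** *Uniformly in $\gamma>0$, the small eigenvalue in the representation $\theta\ne0$ is*

$$\lambda_\theta=4\sin^2\!\big(\tfrac\theta2\big)\,\kappa_z(\gamma)\,\Xi_\theta\,\frac{\omega_x}{2\pi}e^{-[V(z)-V(x)]/\varepsilon}\,[1+o(1)],$$

*where*

$$\Xi_\theta=\exp\Big\{\frac1{2\pi}\int_{\mathbb R}\log\frac{1-P(y)^2}{1-2P(y)\cos\theta+P(y)^2}\,\frac{dy}{y^2+1/4}\Big\}.$$

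This factor was predicted in [Me, GP]. For $\gamma\gg\varepsilon$ we have $\Xi_\theta\to1$, and we recover the nearest-neighbour walk to which the analysis of [BD] applies. For $\gamma\ll\varepsilon$ we have $4\sin^2(\theta/2)\,\Xi_\theta\sim\gamma I/\varepsilon$ for every $\theta\ne0$. The nonzero small eigenvalues then merge, and an escaping particle is equally likely to settle in any well.

### 4.3 Optimality in higher dimension

Let $V(q)=V_1(q_1)-\sum_{j\ge2}\cos2\pi q_j$, with $V_1$ as in Section 4.1. The eigenvalue of Corollary 4.1 is then an eigenvalue of $-L$. If $\gamma/\varepsilon$ stays bounded, it is smaller than the Kramers–Langer value by a factor bounded away from 1.

Thus the range in (ii) is optimal in every dimension, and the last assumption of (iii) cannot be dropped. Here the saddle connections lie on the line fixed by the reflections $q_j\mapsto-q_j$, $j\ge2$.

## 5 Proofs – Estimating eigenvalues

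### 5.1 Relaxation inside the basins

For a function $u$ on phase space, define the moments

$$u_0=\int u\,d\mathcal M,\qquad u_1=\int pu\,d\mathcal M,\qquad u_2=\int(p\otimes p-\varepsilon\,\mathrm{Id})u\,d\mathcal M .$$

Put $\|u\|_*=\varepsilon^{-1/2}\|u_1\|\le\|u\|$ and $\Theta(u)=\sqrt{D(u)/\gamma}$. Gaussian integration by parts and the Gaussian Poincaré inequality give

$$\|u-u_0\|\le\Theta,\quad\|u\|_*\le\Theta,\quad\|u_2\|\le C\varepsilon\Theta,\quad\big\||p|(u-u_0)\big\|\le C\sqrt\varepsilon\,\Theta .\tag{5.1}$$

Let $\nabla^*$ be the adjoint of $\nabla$ in $L^2(m)$. For an $H^1$ vector field $F(q)$, taking $f=p\cdot F$ in (2.1) yields

$$\varepsilon\langle\nabla^*F,u_0\rangle=\langle\nabla F,u_2\rangle+\gamma\langle F,u_1\rangle+\langle F,(Lu)_1\rangle .\tag{5.2}$$

**Lemma 5.1.** *For $u$ in the domain of $L$ and $0<t\le1$, there is $g\in H^2(\mathbb T^d)$ such that*

$$\|u-g\|+\sqrt{t\varepsilon}\,\|\nabla g\|\le C\big[\Theta+\sqrt t\,(\gamma\Theta+\|Lu\|_*)\big].$$

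*Proof.* Let $g=(1+t\varepsilon\nabla^*\nabla)^{-1}u_0$, and put

$$Y^2=\|u_0-g\|^2+t\varepsilon\|\nabla g\|^2=t\varepsilon\langle\nabla^*\nabla g,u_0\rangle .$$

Bochner's identity $\|\nabla^2g\|^2=\|\nabla^*\nabla g\|^2-\varepsilon^{-1}\langle\nabla g,\nabla^2V\,\nabla g\rangle$ gives $t\varepsilon\|\nabla^2g\|\le CY$. By (5.2) with $F=\nabla g$, and by (5.1),

$$Y^2\le CY\Theta+\sqrt t\,Y(\gamma\Theta+\|Lu\|_*).$$

The claim follows, since $\|u-u_0\|\le\Theta$. ∎

**Lemma 5.2.** *There is $\Lambda=\Lambda(\varepsilon)\ge e^{1/\sqrt\varepsilon}$, with $\varepsilon\log\Lambda\to0$, such that*

$$\|\Pi^\perp u\|^2\le\Lambda\big[D(u)/\gamma_*+\|Lu\|_*^2\big].$$

*Proof.* Cover $\mathbb T^d$ by finitely many open balls of radius $r$, and choose one of them, $B_i$, containing $x_i$. Suppose a ball $B$ of the cover meets $\Omega_i$. Following a gradient line, we join $B$ to $B_i$ by a chain of overlapping balls on which $V\le\min_BV+Cr$.

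Let $c_i$ be the Lebesgue average of $g$ over $B_i$. The unweighted Poincaré inequality along the chain gives

$$\int_B|g-c_i|^2dm\le C_re^{Cr/\varepsilon}\|\nabla g\|^2 .$$

Since $r$ is arbitrary, $\|\Pi^\perp g\|^2\le e^{o(1)/\varepsilon}\|\nabla g\|^2$, uniformly in $g$. Now apply Lemma 5.1 with $t=1$, and use $(1+\gamma)^2\Theta^2\le4D(u)/\gamma_*$. ∎

### 5.2 The flux matrix

Set

$$\rho=\gamma_*\Lambda^{-2},\qquad T=\rho(\rho-L)^{-1},\qquad\mathcal C(a,b)=\rho\langle a,(1-T)b\rangle .$$

The operator $T$ is Markovian and preserves $\mu$. Since $T^*=RTR$, the form $\mathcal C$ is symmetric on $\mathbb R^n$. It vanishes on constants.

If $u=T\varphi$, then $Lu=\rho(u-\varphi)$, and therefore

$$\operatorname{Re}\mathcal C(\varphi,\varphi)=D(u)+\rho\|u-\varphi\|^2 .\tag{5.3}$$

In particular $\|Lu\|^2\le\rho\operatorname{Re}\mathcal C(\varphi,\varphi)$. Lemma 5.2 gives

$$\|\Pi^\perp T\varphi\|^2\le2\Lambda^{-1}\operatorname{Re}\langle\varphi,(1-T)\varphi\rangle,\tag{5.4}$$

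and the same holds for $T^*$.

For a well $W$, we also write $1_W\in\mathbb R^n$ for the indicator of the minima in $W$. A *vector of level $h$* is a combination of the $1_W$ of that level, with coefficients in $[0,1]$. As a function of $q$, it is constant on each well of level $h$.

The following estimate is proved in Sections 6 and 7.

**Proposition 5.3 (Fluxes).** *Assume (i), (ii) or (iii), and let $a,b$ be fixed vectors of level $h$. Then $\mathcal C(b,b)\le CJ_hw$. Along a sequence on which $\gamma$ and $\Gamma$ converge in $[0,\infty]$, the following hold.*

- *(a) If $\Gamma\to\infty$, or if (iii) holds, then $\mathcal C(a,b)=J_h[\mathcal E_h^K(a,b)+o(w)]$.*
- *(b) If $d=1$ and $\Gamma\to c\in(0,\infty)$, then $\mathcal C(a,b)=J_h[\mathcal E_h^c(a,b)+o(1)]$. Moreover, $\mathcal E^c_h(b,b)=0$ only if $b$ is constant on clusters.*
- *(c) If $d=1$ and $\Gamma\to0$, then $\mathcal C(a,b)=J_h\Gamma[\mathcal E_h^0(a,b)+o(1)]$.*

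*Proof of Proposition 2.1.* Symmetry and the sign properties pass from $\mathcal C$ to $\mathcal E_h^c$ by (b), which also determines the kernel.

Let $c_k\to c\in[0,\infty]$. By (b) we can choose $\varepsilon_k\to0$ such that $c_k\varepsilon_k\to0$ and

$$|\mathcal C(a,b)/J_h-\mathcal E_h^{c_k}(a,b)|\le\min(c_k,1)/k\qquad\text{at }(\varepsilon,\gamma)=(\varepsilon_k,c_k\varepsilon_k).$$

Proposition 5.3, applied along this sequence, gives the continuity and the two limits. ∎

**Lemma 5.4.** *Let $\mathcal Q(a,b)=-\langle a,Qb\rangle$. Then $\mathcal C(a,a)=[1+o(1)]\,\mathcal Q(a,a)$, uniformly in $a\in\mathbb C^n$.*

*Proof.* It is enough to argue along sequences on which $\gamma$ and $\Gamma$ converge. For each level and each cluster, select the vectors $1_W$ of all wells of the cluster but one. A cluster of $k$ wells lowers the number of components of the sublevel set by $k-1$. So we obtain $n-1$ vectors $b_1,\dots,b_{n-1}$, of levels $h_1,\dots,h_{n-1}$.

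Together with the constant vector they form a basis. Indeed, in a linear relation consider the lowest level that occurs. Vectors of higher levels are constant on its clusters, so comparison with the omitted wells shows that its coefficients vanish.

Divide the entries $\mathcal C(b_k,b_l)$ and $\mathcal Q(b_k,b_l)$ by $w\sqrt{J_{h_k}J_{h_l}}$. If $h_k=h_l=h$, then (2.3) gives

$$\mathcal Q(b_k,b_l)=J_h[\mathcal E_h(b_k,b_l)+o(w)].$$

Indeed, lower levels do not contribute and higher ones are exponentially smaller. By Propositions 5.3 and 2.1, the normalised diagonal blocks of $\mathcal C$ and $\mathcal Q$ have the same positive definite limits.

If $h_k<h_l$, then $\mathcal Q(b_k,b_l)=O(J_{h_l}w)$. The function $b_l-Tb_l$ has mean zero. It is nonnegative where $b_l=1$ and nonpositive elsewhere. Hence

$$|\mathcal C(b_k,b_l)|\le\mathcal C(b_l,b_l)=O(J_{h_l}w).\tag{5.5}$$

The normalised off-diagonal blocks therefore tend to zero. ∎

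### 5.3 Proof of Theorem 3.1

*Part 1.* An eigenvalue $\lambda$ of $-L$ corresponds to the eigenvalue $s=\lambda/(\rho+\lambda)$ of $1-T$, with the same algebraic multiplicity. Put $S=-Q/\rho$. Its eigenvalues $\beta_k=\nu_k/\rho$ are exponentially small, because $w\le\gamma_*/\varepsilon$.

By (5.4), $\|\Pi^\perp T\|=o(1)$. The eigenvalues of $1-T$ with $|s|\le\frac12$ are thus the zeros, with multiplicity, of the determinant of the Schur complement (see [SZ])

$$\mathsf F(s)=\Pi(1-T)\Pi-s-\Pi T\Pi^\perp(1-s-\Pi^\perp T\Pi^\perp)^{-1}\Pi^\perp T\Pi .$$

By (5.4) and Lemma 5.4,

$$\mathsf F(s)=S-s+S^{1/2}K(s)S^{1/2},\qquad\|K(s)\|\le\eta=o(1),\tag{5.6}$$

with $K$ holomorphic.

Replace $K$ by $\tau K$, where $0\le\tau\le1$. Outside the discs $|s-\beta_k|\le\eta\beta_k$ we have $\|S^{1/2}(S-s)^{-1}S^{1/2}\|<1/\eta$, so the matrix is invertible there. By continuity in $\tau$, each connected component of the union of the discs contains as many zeros as centres. There are therefore exactly $n$ zeros, and they can be ordered so that $s_k=\beta_k[1+O(n\eta)]$. This proves part 1.

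All the operators used commute with the symmetries of $V$. The argument can thus be restricted to any isotypic component.

*Part 2.* Let $-L\varphi=\lambda\varphi$, with $\|\varphi\|=1$ and $|s|>\frac12$. We have $s\Pi\varphi=\Pi(1-T)\varphi=o(1)$, so $\|\Pi^\perp\varphi\|\ge\frac12$. Also $\operatorname{Re}\lambda=D(\varphi)=\gamma\Theta^2$ and $\|L\varphi\|_*\le|\lambda|\Theta$.

If $|\lambda|\le1+\gamma$, Lemma 5.2 gives $\operatorname{Re}\lambda\ge\gamma_*/(20\Lambda)$.

Otherwise, Lemma 5.1 with $t=|\lambda|^{-2}$ gives $\|\varphi-g\|\le C\Theta$ and $\sqrt\varepsilon\|\nabla g\|\le C|\lambda|\Theta$. By (2.1),

$$|\lambda|\,|\langle g,\varphi\rangle|=|\langle\nabla g,\varphi_1\rangle|\le C|\lambda|\Theta^2 .$$

Hence $1\le C\Theta+C\Theta^2$, and $\operatorname{Re}\lambda\ge\gamma/C'$.

*Part 3.* Constants are invariant under both semigroups. Let $v$ be a unit eigenvector of $-Q$ with eigenvalue $\nu=\rho\beta>0$, and solve $(1-T+\beta)\psi=2\beta v$. By (5.6),

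$$\beta\mathsf F(-\beta)^{-1}=\beta(S+\beta)^{-1}+O(\eta).$$

Hence $\Pi\psi=v+o(1)$, while $\Pi^\perp\psi=o(1)$ by (5.4). The function $\varphi=T\psi$ then satisfies $\varphi=v+o(1)$ and

$$L\varphi=-\nu(2v-\psi)=-\nu\varphi+o(\nu).$$

By Duhamel's formula,

$$\|e^{tL}\varphi-e^{-\nu t}\varphi\|\le\int_0^te^{-\nu(t-t')}\|(L+\nu)\varphi\|\,dt'=o(1)$$

uniformly in $t$. Applying this to an orthonormal eigenbasis of $Q$ ends the proof. ∎

## 6 Proofs – Fluxes above the turnover

From now on, $a$ and $b$ are vectors of level $h$, $J=J_h$ and $u=Tb$. Thus

$$0\le u\le1,\qquad|Lu|\le\rho,\qquad\mathcal C(a,b)=-\langle a,Lu\rangle .$$

### 6.1 A priori bounds

For fixed $K$, we have $\mu(H\ge h-K\varepsilon)\le Ce^K\varepsilon^{-d}J$. Also $\rho\varepsilon^{-d}=o(w)$. Hence

$$\langle f,Lu\rangle=o(Jw)\quad\text{if $f$ is bounded and supported in }\{H\ge h-K\varepsilon\}.\tag{6.1}$$

Near a saddle $z$ of height $h$, choose axes that diagonalise $\nabla^2V(z)$, the first one pointing into $z^+$. Write $q=z+\sqrt\varepsilon\,x$ and $p=\sqrt\varepsilon\,y$, with $x=(x_1,x')$. In this section $x_1$ denotes this coordinate. Then

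$$d\mu=Je^{-(H-h)/\varepsilon}dx\,dy .$$

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. The closures of distinct wells meet only at saddles. By gluing, we obtain a smooth $f:\mathbb T^d\to[0,1]$ with the following properties, for some fixed $r,\delta>0$.

- In the ball of radius $r$ around each saddle $z$ of height $h$, we have $f=a(z^-)+[a]_z\chi(x_1)$.
- On the rest of $\{V<h\}$, we have $f=a$.
- Outside the balls, the first and second derivatives of $f$ are $O(1/\varepsilon)$ and vanish on $\{V<h+\delta\}$.

Applying (6.1) to $a-f$, and then (2.1), we get

$$\mathcal C(a,b)=\langle p\cdot\nabla f,u\rangle+o(Jw)=\langle\nabla f,u_1\rangle+o(Jw).\tag{6.2}$$

Take $a=b$. Since $|u|\le1$, the main term is $O(J)$. By (5.1) and (5.3), it is also at most

$$\sqrt\varepsilon\|\nabla f\|\Theta\le C\big(J\,\mathcal C(b,b)/\gamma\big)^{1/2}.$$

Thus $\mathcal C(b,b)\le CJ\min(1,1/\gamma)$.

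For $d=1$ we use a second test function, $f=b\,\zeta((H-h)/\varepsilon)$, where $\zeta=1$ on $(-\infty,-2]$ and $\zeta=0$ on $[-1,\infty)$. Then $\mathcal Af=0$ and $D(f)\le CJ\Gamma$. Therefore

$$\mathcal C(b,b)\le C\big(J\Gamma\,\mathcal C(b,b)\big)^{1/2}+o(Jw).$$

This proves the first assertion of Proposition 5.3. By (5.3),

$$D(u)\le CJw,\qquad\|u-b\|^2\le CJ\Lambda^2/\varepsilon .\tag{6.3}$$

Since $\Lambda$ is subexponential, for every $\delta>0$ the integrals

$$\int_{H\le h-\delta}|u-b|^2dq\,dp,\qquad\int_{V\le h-\delta}|u_0-b|^2dq\tag{6.4}$$

are exponentially small.

Finally, write $u-b=(u-u_0)+(u_0-b)$. Apply the last bound of (5.1) to the first term, and the Gaussian tail of $\mathcal M$ with (6.3) to the second. For every $\delta>0$ we obtain

$$\int_{|p|\ge\delta}|u-b|^2d\mu\le C_\delta J/\Gamma+o(J).\tag{6.5}$$

### 6.2 Bounded friction

We prove (a) when $\gamma\to\gamma_0<\infty$. Fix a saddle $z$ of height $h$, and write $\omega=\omega_z$. The number $\lambda_+=\omega\kappa_z(\gamma)$ solves $\lambda_+(\lambda_++\gamma)=\omega^2$. Put

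$$\ell(x,y)=y_1+(\gamma+\lambda_+)x_1 ,$$

and let $\Phi$ be the standard normal distribution function.

**Lemma 6.1.** *As a function of $(x,y)$, $u$ converges weakly-$*$ to*

$$v=b(z^-)+[b]_z\,\Phi\big(\sqrt{\lambda_+/\gamma}\;\ell(x,y)\big),$$

*evaluated at $\gamma=\gamma_0$. For $\gamma_0=0$, the last factor is $1_{\{\ell>0\}}$.*

Granting the lemma, dominated convergence shows that the contribution of $z$ to (6.2) is

$$J[a]_z\int\chi'(x_1)\,y_1\,v\;e^{-(|y|^2+x\cdot\nabla^2V(z)x)/2}dx\,dy+o(J).$$

Integrating by parts in $y_1$, and using $\lambda_+(\lambda_++\gamma)=\omega^2$, we find

$$\int y_1v\,e^{(\omega^2x_1^2-y_1^2)/2}dy_1=\kappa_z(\gamma_0)[b]_z$$

for every $x_1$. The transverse Gaussian integrals give $A_z$. The region outside the balls contributes $o(J)$. This proves (a).

*Proof of Lemma 6.1.* Fix a ball $\mathfrak B$ in the variables $(x,y)$, so that $\mu(\mathfrak B)\asymp J$. Start $X_t$ from $\mu(\cdot\,|\,\mathfrak B)$. It suffices to show that $\mathbb Eu(X_0)-\mathbb Ev(X_0)\to0$. We have

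$$\operatorname{Law}(X_t)\le\mu/\mu(\mathfrak B),\qquad\mathbb Eu(X_0)=\mathbb Eu(X_t)+O(\rho t).\tag{6.6}$$

*Step 1: leaving the saddle.* The process $Y_t=X_t-(z,0)$ has drift $\mathsf AY+O(|Y|^2)$. The matrix $\mathsf A$ has the simple eigenvalue $\lambda_+$, with left eigenvector $\ell$. The right eigenvector $v_+$ is a positive multiple of $(e_1,\lambda_+e_1)$, normalised by $\ell(v_+)=1$. The other eigenvalues have nonpositive real part. Hence, uniformly for bounded $\gamma$,

$$\|e^{t\mathsf A}-e^{\lambda_+t}v_+\otimes\ell\|\le Ce^{\lambda_+t/2}.$$

Let $Y^0$ solve the linearised equation, with the same noise and initial value. Put $r_t=\sqrt\varepsilon\,e^{\lambda_+t}$. Then, in $L^2(\mathbb P)$,

$$Y_t^0/r_t=\xi v_++O(e^{-\lambda_+t/2}),\qquad\xi=\ell(x,y)+\sqrt{2\gamma}\int_0^\infty e^{-\lambda_+t}dB^1_t ,$$

where $(x,y)$ is the rescaled initial point. The variable $M=\sup_t|Y_t^0|/r_t$ is tight. Indeed, an integration by parts bounds it by $C(1+\sup_te^{-\lambda_+t/2}|B_t|)$.

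Duhamel's formula gives

$$|Y_t-Y_t^0|\le C\int_0^te^{\lambda_+(t-t')}|Y_{t'}|^2dt' .$$

By a continuity argument, $|Y_t-Y^0_t|\le CM^2r_t^2$ as long as $Mr_t$ is below a small constant. Put $t_\varepsilon=|\log\varepsilon|/(2\lambda_+)$. For fixed $s$, on the event that $Me^{\lambda_+s}$ is below this constant,

$$Y_{t_\varepsilon+s}=e^{\lambda_+s}\big(\xi v_++o(1)\big)+O(M^2e^{2\lambda_+s}),\tag{6.7}$$

where $o(1)$ is meant in probability. Note that $\rho t_\varepsilon\to0$.

*Step 2: the case $\Gamma\to\infty$.* The variable $\xi$ has a uniformly bounded density. Given $\eta>0$, (6.7) lets us choose $s<0$ and $\delta>0$ such that, with probability at least $1-\eta$,

$$|p_{t_\varepsilon+s}|\ge\delta,\qquad q_{t_\varepsilon+s}\in z^{\operatorname{sign}\xi}.$$

By (6.5) and (6.6),

$$|\mathbb Eu(X_0)-\mathbb Eb(z^{\operatorname{sign}\xi})|\le\eta+C_\delta\Gamma^{-1/2}+o(1).$$

Given $(x,y)$, the variable $\xi$ is Gaussian with mean $\ell(x,y)$ and variance $\gamma/\lambda_+$. The claim follows.

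*Step 3: case (iii) with $\Gamma\to c\in(0,\infty)$.* Now $\gamma\to0$. It suffices to treat small balls $\mathfrak B$ on which $\ell$ stays away from zero, say $\ell>0$.

Let $\phi$ be the Hamiltonian orbit with $\phi(s)=(z,0)+e^{\omega s}v_++O(e^{2\omega s})$ as $s\to-\infty$. These asymptotics determine it uniquely. On bounded time intervals the dynamics converges to the Hamiltonian flow. So (6.7) implies, for every $s$,

$$X_{t_\varepsilon+s}-\phi\big(s+\omega^{-1}\log\ell(x,y)\big)\to0\quad\text{in probability}.$$

The orbit $\phi$ has energy $h$. It can reach $\{V=h\}$ only at regular points of $V$, so its position lies in $z^+$ whenever its momentum is nonzero.

If its momentum tended to zero, then so would the uniformly continuous derivative $-\nabla V$, and $\phi$ would converge to an equilibrium. This is excluded. Hence there are $\delta,\tau>0$ and infinitely many disjoint intervals $[s_k-\tau,s_k+\tau]$ on which $|p|>\delta$.

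Since $\phi$ is injective, the first $N$ of these pieces of orbit have disjoint neighbourhoods

$$O_k\subset\{|p|>\delta,\ q\in z^+\}.$$

By (6.5), for each $\varepsilon$ one of them satisfies $\int_{O_k}|u-b|^2d\mu\le CJ/N$.

Take $\mathfrak B$ so small that $\omega^{-1}\log\ell$ varies by less than $\tau$ on it. For each $k\le N$ there is then a deterministic time $t_\varepsilon+O(1)$ at which $X\in O_k$ with probability tending to one. By (6.6),

$$\mathbb Eu(X_0)=b(z^+)+O(N^{-1/2})+o(1).$$

Since $N$ is arbitrary, the lemma is proved. ∎

### 6.3 Large friction

Let $\gamma\to\infty$, so that $w=1/\gamma$ and $\Theta^2\le CJ/\gamma^2$. Let $\vartheta$ be a cutoff equal to 1 on $[-K+1,K-1]$, supported in $[-K,K]$, with derivative bounded independently of $K$. At the saddle $z$, choose

$$\chi'(x_1)=Z_K^{-1}\vartheta(x_1)e^{-\omega_z^2x_1^2/2}.$$

The normalisation satisfies $Z_K\to\sqrt{2\pi}/\omega_z$ as $K\to\infty$.

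Apply (5.2) with $F=\nabla f$. We have

$$|\langle\nabla^2f,u_2\rangle|\le C\varepsilon\|\nabla^2f\|\Theta=O(J/\gamma),\qquad\langle\nabla f,(Lu)_1\rangle=O(\rho J).$$

Hence (6.2) becomes $\gamma\,\mathcal C(a,b)=\varepsilon\langle\nabla^*\nabla f,u_0\rangle+o(J)$. By dominated convergence, the contribution of $z$ is

$$-J(2\pi)^{d/2}Z_K^{-1}[a]_z\int\vartheta'(x_1)\,u_0\,e^{-x'\cdot\nabla^2V(z)x'/2}dx+o(J).\tag{6.8}$$

It remains to evaluate $u_0$ near $x_1=\pm K$. By Lemma 5.1 with $t=1$, and since $\|Lu\|^2\le\rho\,\mathcal C(b,b)$, there is $g$ with

$$\int\big(|u_0-g|^2+|\nabla_xg|^2\big)e^{(h-V)/\varepsilon}dx\le C .$$

Fix $r_1>0$, take $K$ large, and consider the tube

$$\{|x'|\le r_1,\ K-1\le x_1\le r/\sqrt\varepsilon\}.$$

On it $(h-V)/\varepsilon\ge x_1^2/C$, provided $r$ is small. By the Cauchy–Schwarz inequality, the integral of $|u_0-g|+|\partial_{x_1}g|$ over the tube is at most $C_{r_1}e^{-K^2/C'}$.

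On the last unit slab of the tube, $u_0\to b(z^+)$ in $L^1(dx)$ by (6.4). Integrating $\partial_{x_1}g$ back to the first slab gives

$$\int_{|x'|\le r_1,\ K-1\le x_1\le K}|u_0-b(z^+)|\,dx\le C_{r_1}e^{-K^2/C'}+o(1).$$

The same holds on the other side, with $b(z^-)$. Let $\varepsilon\to0$, then $K\to\infty$, then $r_1\to\infty$. Then (6.8), divided by $J$, tends to $A_z\omega_z[a]_z[b]_z$. Since $\kappa_z(\gamma)\sim\omega_z/\gamma$, this completes the proof of (a). ∎

## 7 Proofs – Fluxes at and below the turnover

Let $d=1$ and $\Gamma\to c\in[0,\infty)$, so that $w\asymp\Gamma$. On each half-plane $\sigma p>0$ we use the coordinates $q$ and $E=(H-h)/\varepsilon$. In these coordinates

$$\mathcal A=p\,\partial_q,\qquad\partial_p=\frac p\varepsilon\,\partial_E,\qquad d\mu=Je^{-E}\frac{dq\,dE}{|p|}.$$

By (6.3),

$$\sum_\sigma\iint|p|\,|\partial_Eu|^2e^{-E}dq\,dE=\frac{D(u)}{J\Gamma}\le C.\tag{7.1}$$

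By (2.1) and (6.1), bounded smooth functions $f$ supported in $\{|E|\le K\}$ satisfy

$$\sum_\sigma\iint\big(\sigma\,\partial_qf\;u+\Gamma|p|\,\partial_Ef\,\partial_Eu\big)e^{-E}dq\,dE=o(\Gamma).\tag{7.2}$$

### 7.1 The limiting problem

Parametrise the arc $\alpha=(W,\sigma)$ by $s=\int\sqrt{2(h-V)}\,|dq|$, measured in the direction of motion. Thus $0<s<l_\alpha:=I_W/2$. On compact sets of $(s,E)$, $|p|$ converges uniformly to $\sqrt{2(h-V)}$.

Pass to a subsequence along which, on every arc, $u$ converges weakly-$*$ to a function $v_\alpha(s,E)$, and $\partial_Eu$ converges weakly in $L^2_{\rm loc}$. The limits that we compute will not depend on the subsequence. By (7.1) and (7.2),

$$\partial_sv_\alpha+c\,(\partial_E^2-\partial_E)v_\alpha=0,\qquad\iint|\partial_Ev_\alpha|^2e^{-E}ds\,dE\le C.\tag{7.3}$$

For $\psi\in C_c^\infty$, the function $s\mapsto\int\psi v_\alpha e^{-E}dE$ therefore has a square-integrable derivative. So $v_\alpha$ has weak-$*$ limits $v_\alpha(0,\cdot)$ and $v_\alpha(l_\alpha,\cdot)$ at both ends.

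**Lemma 7.1.** *For every compact interval $\mathcal I\subset(0,l_\alpha)$ and almost every $E$,*

$$\int_{\mathcal I}|v_\alpha(s,E)-b(W)|^2ds\le C_{\mathcal I}\,e^E,\tag{7.4}$$

$$v_\alpha(l_\alpha,E)=v_{\alpha'(E)}(0,E).\tag{7.5}$$

*Proof.* Choose $\delta>0$ such that $V\le h-2\delta$ over $\mathcal I$. For $-\delta/\varepsilon\le E'<E$,

$$|u(q,E)-u(q,E')|^2\le e^E\int_{E'}^E|\partial_Eu|^2e^{-E''}dE'' .$$

In this range $|p|\ge\sqrt{2\delta}$, so (7.1) bounds the integral of the right-hand side over $q$ by $Ce^E$. Now average over $E'\in[-\delta/\varepsilon,-\delta/2\varepsilon]$, where $u$ tends to $b(W)$ in mean square by (6.4). Weak lower semicontinuity gives (7.4).

For (7.5), take $\psi\in C_c^\infty$ supported in $(0,\infty)$ or in $(-\infty,0)$, and fix a small $\eta>0$. For small $\varepsilon$ and $E\in\operatorname{supp}\psi$, the level curve $\{H=h+\varepsilon E\}$ arriving along $\alpha$ continues along $\alpha'(E)$.

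These pieces of level curves form a tube. On it we take $f=\psi(E)\vartheta$, and we take $f=0$ elsewhere. The function $\vartheta$ depends only on $q$ on each half-plane. It rises from 0 to 1 on $\alpha$, at distances between $2\eta$ and $\eta$ from the end of the well. It stays equal to 1 near that end, and falls back to 0 in the same way on $\alpha'$.

The support of $f$ has length $O(\eta)$ in $q$. By (7.1), the second term of (7.2) is thus $O(\eta^{1/2})$. The first term converges to the difference between an average of $\int\psi v_\alpha e^{-E}dE$ near $s=l_\alpha$ and an average of $\int\psi v_{\alpha'}e^{-E}dE$ near $s=0$. Letting $\eta\to0$ gives (7.5). ∎

We next express the flux in terms of $v$. Let $\zeta$ be smooth, equal to 1 near $-\infty$ and to 0 on a neighbourhood of $[0,\infty)$. The function $f=1_W\zeta(E)$ satisfies $\mathcal Af=0$. By (6.1) and (2.1),

$$\mathcal C(1_W,b)=\gamma\varepsilon\langle\partial_pf,\partial_pu\rangle+o(J\Gamma).$$

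By (7.1), the region within distance $\eta$ of the ends of $W$ contributes $O(J\Gamma\eta^{1/2})$. Hence

$$\frac{\mathcal C(1_W,b)}{J\Gamma}\longrightarrow j_W:=\sum_\sigma\iint\zeta'(E)\,\partial_Ev_{(W,\sigma)}\,e^{-E}ds\,dE .\tag{7.6}$$

### 7.2 The case $c>0$

Let $G_\delta\varphi(E)$ be the mean of $\varphi$ under the Gaussian law with mean $E-\delta$ and variance $2\delta$. By uniqueness of bounded solutions of the heat equation, (7.3) gives

$$v_\alpha(0,\cdot)=G_{cs}\,v_\alpha(s,\cdot),\qquad0<s\le l_\alpha .$$

Taking $s=l_\alpha$ and using (7.5), we see that $(\alpha,E)\mapsto v_\alpha(0,E)$ is a bounded harmonic function for the energy walk. Averaging instead over $s\in\mathcal I$ and using (7.4), we get $v_\alpha(0,E)=b(W)+O(e^{E/2})$. By martingale convergence,

$$v_\alpha(0,E)=U_b(\alpha,E).$$

Multiply (7.3) by $(1-\zeta)e^{-E}$ and integrate. This gives

$$c\,j_W=\sum_\sigma\int(1-\zeta)\big[v_{(W,\sigma)}(0,E)-v_{(W,\sigma)}(l_{(W,\sigma)},E)\big]e^{-E}dE .$$

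By (7.5), the contributions of $E<0$ cancel, and so do those of turning points. What remains is exactly $\mathcal E_h^c(1_W,b)$. This proves the limit in (b).

Suppose that $\mathcal E_h^c(b,b)=0$. Then $D(u)=o(J)$ by (5.3), so $\partial_Ev_\alpha=0$. By (7.4), $v_\alpha=b(W)$ on every arc. Condition (7.5) for $E>0$ then gives $[b]_z=0$ at every saddle of height $h$. This completes the proof of (b).

### 7.3 The case $c=0$

By (7.3), $v_\alpha$ depends only on $E$, and it is continuous. By (7.5), the two arcs of a well $W$ carry the same function $v_W$ on $E<0$. Also by (7.5), successive arcs through a saddle carry the same function on $E>0$. By continuity, all arcs of a cluster take one and the same value $v_*$ at $E=0$.

Formula (7.6) now reads

$$j_W=I_W\int\zeta'\,v_W'\,e^{-E}dE .$$

The left-hand side is the limit of $\mathcal C(1_W,b)/(J\Gamma)$, so it does not depend on $\zeta$. Hence $v_W'=-j_We^E/I_W$ on $E<0$. Since $v_W(-\infty)=b(W)$ by (7.4), we obtain

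$$j_W=I_W\big(b(W)-v_*\big).$$

The sum of the vectors $1_W$ over a cluster is either the constant vector or the indicator of a well of a higher level. The argument leading to (5.5) therefore shows that the $j_W$ of a cluster sum to zero. Thus $v_*=\bar b$ and $j_W=\mathcal E_h^0(1_W,b)$.

This proves (c), and completes the proofs of Proposition 5.3 and Theorem 3.1. ∎

## Appendix A: The Wiener–Hopf computations

Write $\hat\varphi(s)=\int e^{-sE}\varphi(E)\,dE$ and $\varphi_+=\varphi1_{\{E>0\}}$. The operator $G_\delta$ multiplies transforms by $P_\delta(s)=e^{-\delta s(1-s)}$. On the line $s=\frac12+ix$, this equals $e^{-\delta(x^2+1/4)}$.

**Lemma A.1.** *Let $\psi$ be bounded, with $\psi(E)=\psi_\infty+O(e^E)$ as $E\to-\infty$. Suppose that, on $\operatorname{Re}s=\frac12$,*

$$\widehat{\psi-\psi_\infty}=(1-\mathcal K)\,\widehat{\psi_+},$$

*where $x\mapsto\mathcal K(\frac12+ix)$ is positive and its logarithm is a Schwartz function. Then*

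$$\widehat{\psi_+}(1)=\psi_\infty\exp\Big\{-\frac1{2\pi}\int\log\mathcal K(\tfrac12+ix)\,\frac{dx}{x^2+1/4}\Big\}.$$

*Proof.* Let $\Psi(s)=\int_{-\infty}^0e^{-sE}(\psi-\psi_\infty)\,dE$, which is holomorphic for $\operatorname{Re}s<1$. The hypothesis reads $\mathcal K\widehat{\psi_+}=\psi_\infty/s-\Psi$.

By Plemelj's formula, $\mathcal K=\mathcal K_+\mathcal K_-$ on the line, where

$$\log\mathcal K_\pm(s)=\pm\frac1{2\pi}\int\frac{\log\mathcal K(\frac12+ix)}{s-\frac12-ix}\,dx,\qquad\pm\big(\operatorname{Re}s-\tfrac12\big)>0 .$$

Therefore

$$\mathcal K_+\widehat{\psi_+}-\frac{\psi_\infty}{s\,\mathcal K_-(0)}=\frac{\psi_\infty}s\Big(\frac1{\mathcal K_-(s)}-\frac1{\mathcal K_-(0)}\Big)-\frac{\Psi}{\mathcal K_-}.$$

The two sides are holomorphic in the right and left half-planes, respectively. They are continuous up to the line and tend to zero at infinity. By Liouville's theorem they vanish. Hence $\widehat{\psi_+}(1)=\psi_\infty/(\mathcal K_+(1)\mathcal K_-(0))$, which is the claim. ∎

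*Proof of Corollary 4.1.* Let $x_1\in z^+$, $b=1_{z^+}$ and $c=\Gamma$. Put

$$f_1=U_b((z^+,+),\cdot),\qquad f_2=U_b((z^-,-),\cdot),\qquad\psi=f_1-f_2 .$$

The walk returns to $z$ after two steps, so

$$f_1=G_{\Delta_1}(f_1-\psi_+),\qquad f_2=G_{\Delta_2}(f_2+\psi_+).$$

By (2.2), the transforms of $f_1-1$ and $f_2$ exist for $0<\operatorname{Re}s<1$. Solving for them shows that Lemma A.1 applies with $\psi_\infty=1$ and

$$\mathcal K=\frac{1-P_{\Delta_1+\Delta_2}}{(1-P_{\Delta_1})(1-P_{\Delta_2})}.$$

Thus

$$\mathcal E_h^\Gamma(b,b)=\widehat{\psi_+}(1)=\frac{\Upsilon(\Delta_1)\Upsilon(\Delta_2)}{\Upsilon(\Delta_1+\Delta_2)}.$$

This quantity tends to 1 uniformly for $\gamma>\sqrt\varepsilon$, while $\kappa_z(\gamma)\to1$ uniformly for $\gamma\le\sqrt\varepsilon$. The corollary follows from Theorem 3.1 and $\nu_2=J_h\mathcal E_h(b,b)(\mu_1^{-1}+\mu_2^{-1})$. ∎

*Proof of Corollary 4.2.* Number the wells $W_j$ from left to right, and put $b(W_j)=e^{ij\theta}$ and $\delta=\Gamma I/2$. Let

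$$f_R=U_b((W_0,+),\cdot),\qquad f_L=U_b((W_0,-),\cdot),\qquad\psi=f_R-e^{-i\theta}f_L .$$

By translation symmetry,

$$f_R=G_\delta(f_L+e^{i\theta}\psi_+),\qquad f_L=G_\delta(f_R-\psi_+).$$

Solving for the transforms of $f_R-1$ and $f_L-1$, we find that Lemma A.1 applies with $\psi_\infty=1-e^{-i\theta}$ and

$$\mathcal K=\frac{1-2P_\delta\cos\theta+P_\delta^2}{1-P_\delta^2}.$$

Write $b^*$ for the complex conjugate of $b$, and extend $\mathcal E_h^\Gamma$ bilinearly. Each of the $n$ saddles contributes

$$(1-e^{i\theta})\,\widehat{\psi_+}(1)=4\sin^2(\theta/2)\,\Xi_\theta$$

to $\mathcal E_h^\Gamma(b^*,b)$. Its contribution to the Kramers form is $4\sin^2(\theta/2)\,\kappa_z(\gamma)$. Since $Q$ is circulant, $b$ is an eigenvector of $-Q$, with eigenvalue $J_h\mathcal E_h(b^*,b)/(n\mu_1)$. We conclude as in the previous proof. ∎
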